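\documentclass[11pt,reqno]{amsart}
\usepackage[text={155mm,230mm},centering]{geometry}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notations}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\title[Non-noetherian Calabi-Yau algebras]{Calabi-Yau algebras of polynomial growth and the noetherian question of Artin and Schelter}
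\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a prime graded Calabi-Yau algebra of dimension four which has finite Gelfand-Kirillov dimension and is neither left nor right noetherian. It is given by a quiver with two vertices, five arrows and six cubic relations. Thus the noetherian question of Artin and Schelter has a negative answer for regular quiver algebras and for regular $\Z$-algebras. We also obtain Koszul examples in every dimension at least four, and a non-noetherian connected Artin-Schelter Gorenstein domain of polynomial growth.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1987, Artin and Schelter \cite{AS} proposed a homological definition of noncommutative polynomial rings, now called Artin-Schelter (AS) regular algebras. A basic question going back to their paper is:
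\begin{center}
\emph{Is every AS-regular algebra of polynomial growth noetherian?}
\end{center}
For connected algebras of global dimension at most three the answer is yes, by the classification of Artin, Tate and Van den Bergh \cite{ATV} and of Stephenson \cite{St1,St2}. The growth condition is necessary by Stephenson and Zhang \cite{SZ}, and Zhang \cite{Zh} described the non-noetherian regular algebras of dimension two, which have exponential growth.

The notion of regularity has since been extended to $\Z$-algebras \cite{BP,VdBQ} and to quiver algebras \cite{MV,MM}. Reyes, Rogalski and Zhang \cite{RRZ} in the connected case, and Reyes and Rogalski \cite{RR} for quivers, proved that the regular algebras are exactly the graded twisted Calabi-Yau algebras. Much is known about their homological algebra. For instance, in the Koszul case they are dual to Frobenius algebras \cite{Sm,MV}, and for connected algebras with semisimple Nakayama automorphism this duality respects the Batalin-Vilkovisky structures on Hochschild cohomology \cite{CYZ,Liu}. Less is known about them as rings. Reyes and Rogalski \cite{RR} gave a positive answer to the above question for all quivers in dimension at most two. In this paper we show that the answer for quivers is negative in every dimension at least four.

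Let $k$ be a field which is not algebraic over a finite field, and choose multiplicatively independent elements $p_1,p_2,p_3\in k^\times$. In characteristic zero one may take $2,3,5$; otherwise take three distinct monic irreducible polynomials over the prime field, evaluated at a transcendental element. Let $Q$ be the quiver with vertices $0,1$, two arrows $u,v:0\to1$ and three arrows $x_1,x_2,x_3:1\to0$. Let $\Pi$ be the quotient of $kQ$ by the six relations
\begin{equation}\label{relations}
\begin{aligned}
r_i&=p_{i+1}\,ux_iv-p_{i+2}\,vx_iu,\\
s_i&=x_{i+1}(p_iu-v)x_{i+2}-x_{i+2}(u-p_iv)x_{i+1},
\end{aligned}
\qquad i\in\Z/3.
\end{equation}

\begin{theorem}\label{main}
The algebra $\Pi$ is Calabi-Yau of dimension $4$, and in particular AS-regular. It is prime, it has Gelfand-Kirillov dimension $6$, and it is neither left nor right noetherian.
\end{theorem}

The Koszul property does not help.

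\begin{theorem}\label{mainKoszul}
For every $d\geq4$ there is a prime Koszul Calabi-Yau algebra of dimension $d$, on a quiver with six vertices, which has finite Gelfand-Kirillov dimension and is neither left nor right noetherian.
\end{theorem}

Passing to one vertex of $Q$ we get a connected algebra.

\begin{theorem}\label{mainGor}
The algebra $R=e_0\Pi e_0$ is a connected graded domain, generated by six elements of degree one, with Hilbert series $(1+t^3)/(1-t)^6$. It is AS-Gorenstein of injective dimension $4$, and it is neither left nor right noetherian.
\end{theorem}

The algebra $R$ has infinite global dimension, so we do not settle the question for \emph{connected} graded regular algebras, the case in which it was first asked. In the language of $\Z$-algebras, that is the case of period one, and our counterexample has period two (Remark \ref{Zalgebra}). We also leave open the case of quivers in dimension three, and that of algebraic extensions of finite fields.

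Let us explain the construction. If $u$ and $v$ were central, the relations $s_i$ would define a pencil of skew polynomial rings over $\PP^1$. Such a pencil has degenerate members, at the points where a coefficient vanishes. We let the $x_i$ move the base, through an action of $\Z^2$ on $\PP^1$. Words in the $x_i$ are paths in the lattice $\Z^3$, and at any given point of $\PP^1$ the relations now degenerate only along a single spiral in this lattice. A sorting argument shows that one spiral does not affect the exactness of the Koszul complex. However, a path which leaves the spiral can never return to it, and the paths which leave at different times generate an infinite direct sum of submodules.

The closest earlier work is that of Rogalski and Sierra \cite{RS}. They also obtain algebras of unexpectedly large polynomial growth by spreading degenerate fibres along infinite orbits; their algebras are generically noetherian of finite global dimension, but not Gorenstein. Twisted sheaves of algebras of the kind we use are the bimodule algebras of Van den Bergh \cite{VdBT}. The self-dual resolution in \S\ref{Sect:bimod} follows the pattern of Ginzburg \cite{Gi} and Van den Bergh \cite{VdBS}, and the passage from Theorem \ref{main} to Theorem \ref{mainKoszul} is a mutation of helices in the sense of \cite{BP}.

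\begin{notation}
Paths are composed from left to right, and modules are right modules unless stated otherwise. The idempotent at a vertex $i$ is $e_i$. For a graded module $N$ we put $N(j)_n=N_{n+j}$, and $A^e=A\otimes A^{op}$. The standard basis of $\Z^3$ is $\ep_1,\ep_2,\ep_3$. We write $\one=(1,1,1)$, $|m|=m_1+m_2+m_3$ and $\ep_I=\sum_{i\in I}\ep_i$. Subscripts in $\{1,2,3\}$ are read modulo $3$.
\end{notation}

\section{Preliminaries on regular algebras}

In this section we fix the definitions and collect the general facts that we need. A \emph{graded quiver algebra} is an $\N$-graded algebra $A$ with finite dimensional components and with $A_0=k\times\cdots\times k$. It is \emph{connected} if $A_0=k$, and \emph{Koszul} if $\Tor_i^A(A_0,A_0)$ is concentrated in degree $i$ for all $i$.

\begin{definition}[\cite{AS,MV}]
A graded quiver algebra $A$ is \emph{AS-regular} of dimension $d$ if it has global dimension $d$, if $\Ext^i_A(A_0,A)=0$ for $i\neq d$, and if $\Ext^d_A(-,A)$ is a bijection between the simple graded right and left modules. A connected algebra $A$ is \emph{AS-Gorenstein} of dimension $d$ if, on both sides, it has injective dimension $d$, $\Ext^i_A(k,A)=0$ for $i\ne d$, and $\Ext^d_A(k,A)\cong k$.
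\end{definition}

\begin{definition}[Ginzburg \cite{Gi}]
A $\Z$-graded algebra $A$ is \emph{Calabi-Yau} of dimension $d$ and index $\ell$ if it has a bounded resolution by finitely generated graded projective bimodules and
$$\RHom_{A^e}(A,A^e)\cong A(\ell)[-d].$$
\end{definition}

A Calabi-Yau graded quiver algebra is AS-regular of the same dimension \cite{RR}.

\begin{lemma}\label{indexKoszul}
A graded quiver algebra which is Calabi-Yau of dimension $d$ and index $d$ is Koszul.
\end{lemma}

\begin{proof}
The minimal bimodule resolution is self-dual, so $\Tor_i^A(A_0,A_0)_j$ and $\Tor_{d-i}^A(A_0,A_0)_{d-j}$ have the same dimension. By minimality the first vanishes for $j<i$ and the second for $j>i$.
\end{proof}

\begin{lemma}\label{criterion}
Let $N$ be a graded module over a graded quiver algebra, and suppose that each term of its minimal projective resolution is finitely generated in a single degree. Let $G_\bullet\to N$ be a complex with the same graded terms as this resolution. If each of its maps is injective on the lowest degree component of its source, then it is a resolution of $N$.
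\end{lemma}

\begin{proof}
The module $N$ is generated by its lowest component, which has the same degree and dimension as that of $G_0$. Hence $G_0\to N$ is a projective cover. Its kernel is the first syzygy of $N$, and we repeat the argument with $G_1$.
\end{proof}

\begin{theorem}[Rickard \cite{Ri}; see also Keller \cite{Ke}]\label{derivedinv}
Let $\Gamma$ be a graded algebra and $X$ a bounded complex of finitely generated graded projective modules which generates the category of perfect complexes. Suppose that $\RHom_\Gamma(X,X)$ has cohomology only in degree $0$, and let $A$ be this cohomology algebra. Then there is an equivalence between the derived categories of graded bimodules taking $\Gamma$ to $A$ and $\RHom_{\Gamma^e}(\Gamma,\Gamma^e)$ to $\RHom_{A^e}(A,A^e)$. In particular, if $\Gamma$ is Calabi-Yau, then so is $A$, with the same dimension and index.
\end{theorem}

\section{A twisted pencil of skew polynomial rings}

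In this section we construct a domain $C$, together with two exact sequences over it. The algebra $\Pi$ will turn out to be an algebra of $2\times2$ matrices with entries in $C$.

\subsection{Lattice paths}

Let $S=k[u,v]$, with fraction field $K$, and put
$$\alpha_i=p_iu-v,\qquad \beta_i=u-p_iv,\qquad q_i=p_{i+1}/p_{i+2}.$$
For $n\in\Z^3$ let $q^n=q_1^{n_1}q_2^{n_2}q_3^{n_3}$, and let $\sigma^n$ be the automorphism $u\mapsto q^nu$, $v\mapsto v$ of $S$. The $q^n$ are exactly the Laurent monomials of total degree $0$ in $p_1,p_2,p_3$, and
\begin{equation}\label{kernel}
q^n=1\quad\Longleftrightarrow\quad n\in\Z\one .
\end{equation}

Let $T$ be the algebra generated by $S$ and $x_1,x_2,x_3$ subject to $x_if=\sigma^{\ep_i}(f)x_i$ for $f\in S$. The words in the $x_i$ form a basis of $T$ as a left and as a right $S$-module. The expressions $r_i$ of \eqref{relations} vanish in $T$. Since $\sigma^{\ep_{i+1}}(\alpha_i)=\alpha_{i+2}$ and $\sigma^{\ep_{i+2}}(\beta_i)=q_{i+2}\beta_{i+1}$, we have in $T$
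\begin{equation}\label{sleft}
s_i=\alpha_{i+2}\,x_{i+1}x_{i+2}-q_{i+2}\beta_{i+1}\,x_{i+2}x_{i+1}.
\end{equation}
Moreover,
\begin{equation}\label{syzygy}
\sum_i p_{i+2}\,s_ix_i=\sum_i p_{i+1}\,x_is_i .
\end{equation}
Indeed, on both sides the left coefficient of $x_{i+1}x_{i+2}x_i$ is $p_{i+2}\alpha_{i+2}$, and that of $x_{i+2}x_{i+1}x_i$ is $-p_{i+2}q_{i+2}\beta_{i+1}$.

Let $B=T/(s_1,s_2,s_3)$. It is graded by $\N^3$, with $x_i$ in multidegree $\ep_i$ and $S$ in multidegree $0$. Each component $B_m$ is a graded left $S$-module, generated by the words in degree $0$.

We regard a word as a path in $\Z^3$, the letter $x_i$ being a step by $\ep_i$. For $n,m\in\Z^3$ let $B(n,m)$ be the left $S$-module generated by the paths from $n$ to $m$, with the relations
\begin{equation}\label{square}
\sigma^z(\alpha_{i+2})\cdot\gamma\, x_{i+1}x_{i+2}\,\gamma'
=q_{i+2}\,\sigma^z(\beta_{i+1})\cdot\gamma\, x_{i+2}x_{i+1}\,\gamma',
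\end{equation}
where $z$ is the end point of the path $\gamma$. Such a relation compares the two routes around a unit square with initial corner $z$. By \eqref{sleft}, $B(0,m)=B_m$, and $B(n,m)$ is $B_{m-n}$ with the scalars twisted by $\sigma^n$. It is zero unless $m-n\in\N^3$.

\begin{lemma}\label{generic}
If $m-n\in\N^3$, then $K\otimes_SB(n,m)$ is one dimensional, and every path from $n$ to $m$ is a basis. Consequently the algebra $D=K\otimes_SB$ is a domain.
\end{lemma}

\begin{proof}
Over $K$, the relations \eqref{square} rewrite $x_jx_i$ with $j>i$ as a nonzero multiple of $x_ix_j$. The only ambiguities are the paths $x_3x_2x_1$ across a unit cube, say from $z$ to $z+\one$. Their two reductions are multiples of $x_1x_2x_3$, and so agree if $K\otimes_S B(z,z+\one)\ne0$. This space has six generators and six relations, and the relations are linearly dependent by \eqref{syzygy}. So it is nonzero, and the first claim follows from the diamond lemma \cite{Be}. It implies that a product of nonzero homogeneous elements of the $\N^3$-graded algebra $D$ is nonzero, which gives the second claim.
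\end{proof}

\subsection{Sorting}

Fix a closed point of $\PP^1=\operatorname{Proj}S$, that is, a homogeneous prime $\fp\subset S$ of height one. Given $c\in\Z^3$ and $\eta\in\{1,-1\}$, we give the step $x_j$ starting at $z$ the \emph{label}
$$3(z_j-c_j)+\eta j,\qquad j=1,2,3.$$
All paths from $n$ to $m$ carry the same set of labels, and these labels are pairwise distinct. Exactly one of these paths carries them in increasing order; we call it the \emph{increasing path}. In particular one route around each unit square is increasing, and the other is decreasing.

\begin{lemma}\label{labels}
One can choose $c$ and $\eta$ so that, in every relation \eqref{square}, the coefficient of the decreasing route is a unit of $S_\fp$. For $\fp=(\alpha_2)$ one can take $c=0$ and $\eta=1$.
\end{lemma}

\begin{proof}
The left coefficient in \eqref{square} vanishes only at $u/v=p_{i+2}^{-1}q^{-z}$, and the right one only at $u/v=p_{i+1}q^{-z}$. These are monomials of total degree $-1$ and $1$ in $p_1,p_2,p_3$. Hence the coefficients which vanish at $\fp$ are either all left coefficients or all right coefficients. If there are none, any choice will do.

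In the first case $\fp$ is the point $p_2^{-1}q^{-c}$ for some $c$. By \eqref{kernel}, the routes with vanishing coefficient are
$$x_1x_2\ \text{at}\ c,\qquad x_2x_3\ \text{at}\ c+\ep_1,\qquad x_3x_1\ \text{at}\ c+\ep_1+\ep_2,$$
and their translates by $\Z\one$. For $\eta=1$ their labels are $(1,2)$, $(2,3)$, $(3,4)$, up to adding a multiple of $3$. So they are all increasing.

In the second case $\fp$ is the point $p_2q^{-c}$ for some $c$, and the routes with vanishing coefficient are
$$x_3x_2\ \text{at}\ c,\qquad x_2x_1\ \text{at}\ c+\ep_3,\qquad x_1x_3\ \text{at}\ c+\ep_3+\ep_2,$$
and their translates by $\Z\one$. For $\eta=-1$ their labels are $(-3,-2)$, $(-2,-1)$, $(-1,0)$, up to adding a multiple of $3$. Again they are increasing.
\end{proof}

When working at $\fp$ we always use such a labelling.

\begin{proposition}\label{flat}
If $m-n\in\N^3$, then $B(n,m)_\fp$ is a free $S_\fp$-module of rank one, generated by the increasing path.
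\end{proposition}

\begin{proof}
Any other path has two consecutive steps with decreasing labels, necessarily in different directions. By Lemma \ref{labels} it is an $S_\fp$-multiple of the path obtained by exchanging these steps, and the exchange lowers the number of inversions. So the increasing path generates $B(n,m)_\fp$. It is not a torsion element, by Lemma \ref{generic}.
\end{proof}

\subsection{The Koszul complex}

Let $\cK=\bigoplus_{I\subseteq\{1,2,3\}}\theta_IB$ be the free right $B$-module on symbols $\theta_I$ of homological degree $|I|$ and multidegree $\ep_I$. We give $\theta_I$ degree $0$ in $u,v$ if $|I|\le1$, and degree $1$ if $|I|\ge2$. Define a right $B$-linear map $d$ by
\begin{equation}\label{Koszuldiff}
\begin{gathered}
d\theta_{\{i\}}=\theta_\emptyset x_i,\qquad
d\theta_{\{i+1,i+2\}}=\theta_{\{i+1\}}\alpha_ix_{i+2}-\theta_{\{i+2\}}\beta_ix_{i+1},\\
d\theta_{\{1,2,3\}}=\sum_ip_{i+2}\,\theta_{\{i+1,i+2\}}x_i .
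\end{gathered}
\end{equation}
Then $d^2\theta_{\{i+1,i+2\}}=\theta_\emptyset s_i=0$, and $d^2\theta_{\{1,2,3\}}=\sum_i p_{i+1}\theta_{\{i\}}s_i=0$ by \eqref{syzygy}. With the rule $\theta_If=\sigma^{\ep_I}(f)\theta_I$ for $f\in S$, the component of multidegree $m$ becomes a complex of graded left $S$-modules
$$\cK_m=\bigoplus_IB(\ep_I,m).$$

\begin{proposition}\label{exactlocal}
If $m\neq0$, then $(\cK_m)_\fp$ is exact for every closed point $\fp$ of $\PP^1$.
\end{proposition}

\begin{proof}
Only subsets $I$ of $J=\{i:m_i>0\}$ contribute. Let $x_j$ be the first step of the increasing path from $0$ to $m$; it carries the smallest of all the labels between $0$ and $m$. For $I\subseteq J\setminus\{j\}$ consider the component
\begin{equation}\label{component}
B(\ep_I+\ep_j,m)_\fp\longrightarrow B(\ep_I,m)_\fp
\end{equation}
of $d$. It puts $x_j$ in front of a path and multiplies by a scalar. If $|I|$ is $0$ or $2$, the scalar is a nonzero constant. If $I=\{i\}$, it is up to sign the coefficient of the route $x_ix_j$ at $0$. This route is decreasing, so the scalar is a unit by Lemma \ref{labels}. Furthermore, the increasing path from $\ep_I$ to $m$ begins with $x_j$. Hence \eqref{component} is an isomorphism, by Proposition \ref{flat}.

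Write $(\cK_m)_\fp=\cK'\oplus\cK''$, where $\cK''$ is the sum of the terms whose index contains $j$ and $\cK'$ is the sum of the others. The component $\cK''\to\cK'$ of $d$ is the direct sum of the maps \eqref{component}. Therefore $d$ is injective on $\cK''$ and $(\cK_m)_\fp=\cK''\oplus d\cK''$, so the complex is exact.
\end{proof}

\subsection{Global sections}

Let $\cL_m$ be the sheaf on $\PP^1$ associated with $B_m$, for $m\in\N^3$. By Proposition \ref{flat} it is a line bundle, and it is globally generated by the words. Thus
\begin{equation}\label{degrees}
\cL_m\cong\cO(\delta_m),\qquad \delta_m\ge0,\qquad \delta_0=\delta_{\ep_i}=0 .
\end{equation}
Let $C_m=\bigoplus_{a\in\Z}H^0(\cL_m(a))$, a free left $S$-module of rank one. It consists of the elements $y\in D_m$ such that $(u,v)^Ny$ lies in the image of $B_m$ for some $N$. Since every $\sigma^m$ preserves the ideal $(u,v)$, the sum $C=\bigoplus_mC_m$ is a subalgebra of $D$, and hence a domain. Put
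$$C_{a,b}=\bigoplus_{|m|=b}H^0(\cL_m(a)),\qquad C^{w}=\bigoplus_{b\ge0}C_{b+w,b}\quad(w\in\Z).$$
Thus $u,v\in C^1$, $x_i\in C^{-1}$ and $C^wC^{w'}\subseteq C^{w+w'}$.

\begin{proposition}\label{twosequences}
There are exact sequences, whose maps are left multiplications by matrices over $C$ not depending on $w$,
\begin{align}
0\to C^{w-2}\to (C^{w-1})^{\oplus2}&\xrightarrow{(u,v)} C^w &&(w\in\Z),\label{base}\\
0\to C^{w+2}\to(C^{w+1})^{\oplus3}\to(C^{w+1})^{\oplus3}&\xrightarrow{(x_1,x_2,x_3)}C^w&&(w\ge-2).\label{fibre}
\end{align}
The last map of \eqref{base} is onto for $w\geq1$, and that of \eqref{fibre} is onto for $w=-1,-2$. For $w=0$ both have cokernel $C_{0,0}=k$.
\end{proposition}

\begin{proof}
The sequence \eqref{base} is the Koszul complex of $u,v$ on the free left $S$-module $C$. The generator of $C_m$ lies in $C^w$ for $w=-\delta_m-|m|$, which is negative unless $m=0$. This gives the cokernels.

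The sequence \eqref{fibre} is defined by the formulas \eqref{Koszuldiff}. In multidegree $0$ it consists of the single term $S_w$, which accounts for the stated cokernels. In multidegree $m\ne0$, put $a=w+|m|$. By Proposition \ref{exactlocal}, the sequence is then obtained by applying $H^0$ to an exact complex of sheaves. The term of this complex indexed by $I$, if nonzero, is a line bundle of degree $\delta_{m-\ep_I}+a$ for $|I|\le1$ and $\delta_{m-\ep_I}+a-1$ for $|I|\ge2$. If $|m|\ge2$, then $a\ge0$, so all terms have $H^1=0$ and $H^0$ preserves exactness. If $|m|=1$, the complex consists of a single isomorphism.
\end{proof}

\section{The Calabi-Yau property}

In this section we identify $\Pi$, compute its Hilbert series, and construct a self-dual bimodule resolution.

\subsection{Resolutions of the simple modules}

We grade $\Pi$ by path length, and we give $C_{a,b}$ the degree $a+b$. Let $k_0,k_1$ be the simple modules at the two vertices.

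\begin{proposition}\label{structure}
There is an isomorphism of graded algebras
$$\Pi\cong\begin{pmatrix}C^0&C^1\\ C^{-1}&C^0\end{pmatrix}.$$
With $P_i=e_i\Pi$, the minimal projective resolutions of the simple modules are
\begin{gather}
0\to P_0(-6)\to P_1(-5)^{\oplus3}\to P_1(-3)^{\oplus3}\to P_1(-1)^{\oplus2}\to P_0\to k_0\to0,\label{res0}\\
0\to P_1(-6)\to P_0(-5)^{\oplus2}\to P_0(-3)^{\oplus3}\to P_0(-1)^{\oplus3}\to P_1\to k_1\to0.\label{res1}
\end{gather}
\end{proposition}

\begin{proof}
Let $\Pi'$ be the matrix algebra. By \eqref{degrees} it is a graded quiver algebra with $\Pi'_0=k\times k$, and $u,v,x_1,x_2,x_3$ is a basis of $\Pi'_1$. For every $i\in\Z$ the row $P_i=(C^{-i},C^{1-i})$ is a right $\Pi'$-module, and $P_0,P_1$ are the indecomposable projectives. Proposition \ref{twosequences} gives exact sequences
\begin{gather*}
0\to P_2(-2)\to P_1(-1)^{\oplus2}\to P_0\to k_0\to0,\\
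0\to P_0(-4)\to P_1(-3)^{\oplus3}\to P_1(-1)^{\oplus3}\to P_2\to0,\\
0\to P_{-1}(-4)\to P_0(-3)^{\oplus3}\to P_0(-1)^{\oplus3}\to P_1\to k_1\to0,\\
0\to P_1(-2)\to P_0(-1)^{\oplus2}\to P_{-1}\to0 .
\end{gather*}
Splicing the first two gives \eqref{res0} over $\Pi'$, and splicing the last two gives \eqref{res1}. These resolutions are minimal for degree reasons. They show that $\Pi'$ is generated in degree one, so that it is a quotient of $kQ$. They also show that its ideal of relations is generated by three cubic relations from $0$ to $1$ and three from $1$ to $0$. The elements $r_i,s_i$ are linearly independent in $kQ$ and vanish in $\Pi'$. Hence $\Pi'=\Pi$.
\end{proof}

Let $H(t)$ be the matrix of Hilbert series of the spaces $e_i\Pi e_j$. By \eqref{res0} and \eqref{res1} it is the inverse of
$$\begin{pmatrix}1+t^6&-2t+3t^3-3t^5\\-3t+3t^3-2t^5&1+t^6\end{pmatrix}.$$
The determinant of this matrix is $1-6t^2+15t^4-20t^6+15t^8-6t^{10}+t^{12}$. Therefore
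\begin{equation}\label{Hilbert}
H(t)=\frac1{(1-t^2)^6}\begin{pmatrix}1+t^6&2t-3t^3+3t^5\\3t-3t^3+2t^5&1+t^6\end{pmatrix}.
\end{equation}

\subsection{The bimodule resolution}\label{Sect:bimod}

\begin{lemma}\label{master}
The element $\sum_ir_is_i$ of $kQ$ is zero modulo cyclic rotation of paths.
\end{lemma}

\begin{proof}
Each cycle that occurs contains every $x_j$ once, in one of two cyclic orders. Fix the order. Then a cycle is determined by the letter, $u$ or $v$, which lies between $x_{j+1}$ and $x_{j+2}$ for each $j$. Record this letter by a commuting variable $u_j$ or $v_j$. For the two orders we obtain, up to sign,
\begin{gather*}
\sum_i(p_iu_i-v_i)(p_{i+1}u_{i+1}v_{i+2}-p_{i+2}u_{i+2}v_{i+1}),\\
\sum_i(u_i-p_iv_i)(p_{i+1}v_{i+1}u_{i+2}-p_{i+2}v_{i+2}u_{i+1}).
\end{gather*}
The first is the determinant with rows $(p_ju_j-v_j)_j$, $(p_ju_j)_j$, $(v_j)_j$. The second is the determinant with rows $(u_j-p_jv_j)_j$, $(p_jv_j)_j$, $(u_j)_j$. Both vanish.
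\end{proof}

Let $\rho$ range over the six relations, and put $r_i^*=s_i$ and $s_i^*=r_i$. A sum over $\rho=\rho'a\rho''$ means the sum over the occurrences of the arrow $a$ in the paths of $\rho$, weighted by their coefficients. Taking the cyclic derivative with respect to $a$ in Lemma \ref{master} gives
\begin{equation}\label{cyclicder}
\sum_\rho\ \sum_{\rho=\rho'a\rho''}\rho''\rho^*\rho'=0\quad\text{in }kQ.
\end{equation}

Define graded projective $\Pi$-bimodules $F_0,\dots,F_4$ with generators
$$[i],\qquad[a],\qquad[\rho],\qquad[a^*],\qquad[i^*]$$
of degrees $0,1,3,5,6$ respectively, where $i$ is a vertex and $a$ an arrow. A generator from $i$ to $j$ spans a copy of $\Pi e_i\otimes e_j\Pi$. Here $[i]$ and $[i^*]$ go from $i$ to $i$, the generators $[a]$ and $[\rho]$ are parallel to $a$ and $\rho$, and $[a^*]$ is opposite to $a$. Writing $s(a)$ and $t(a)$ for source and target, put
\begin{align*}
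d[a]&=a\,[t(a)]-[s(a)]\,a, &
d[\rho]&=\sum_a\sum_{\rho=\rho'a\rho''}\rho'[a]\rho'',\\
d[i^*]&=\sum_{s(a)=i}a[a^*]-\sum_{t(a)=i}[a^*]a,&
d[a^*]&=\sum_\rho\sum_{\rho=\rho'a\rho''}\rho''[\rho^*]\rho' .
\end{align*}

\begin{proposition}\label{CY}
$F_\bullet$ is a bimodule resolution of $\Pi$, and $\Pi$ is Calabi-Yau of dimension $4$ and index $6$.
\end{proposition}

\begin{proof}
The sums $d^2[\rho]$ and $d^2\sum_i[i^*]$ telescope to $\rho[t(\rho)]-[s(\rho)]\rho$ and $\sum_\rho(\rho[\rho^*]-[\rho^*]\rho)$, which vanish. The element $d^2[a^*]$ is the image of the left side of \eqref{cyclicder} under the derivation $kQ\to F_1$ sending each arrow to the corresponding generator, so it vanishes too. Thus $F_\bullet$ is a complex, augmented by $[i]\mapsto e_i$.

The augmented complex consists of graded projective left modules which are bounded below in degree. By the graded Nakayama lemma it is enough to prove that $\Pi_0\otimes_\Pi F_\bullet$ is a resolution of $\Pi_0=k_0\oplus k_1$. This complex has the same terms as the sum of \eqref{res0} and \eqref{res1}. By Lemma \ref{criterion} we need only check that the generators of each term have linearly independent images. This is clear for the $[i]$, the $[a]$ and the $[i^*]$. Since $\Pi$ agrees with $kQ$ in degree two, it holds for the $[\rho]$ because the relations are linearly independent. For the same reason the remaining images
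\begin{gather*}
d[u^*]=-\sum_ip_{i+2}[s_i]vx_i,\qquad d[v^*]=\sum_ip_{i+1}[s_i]ux_i,\\
d[x_j^*]=[r_{j+1}]x_{j+2}\alpha_{j+1}-[r_{j+2}]x_{j+1}\beta_{j+2}\qquad(j=1,2,3)
\end{gather*}
are linearly independent. So $F_\bullet$ is a resolution.

The functor $\Hom_{\Pi^e}(-,\Pi^e)$ turns a component $g\mapsto yg'z$ of a map, where $g,g'$ are generators, into $g'^\vee\mapsto zg^\vee y$. Identify the dual of each generator $[g]$ with $[g^*]$, where $g^{**}=g$. Then the formulas for $d[\rho]$ and $d[a^*]$ are exchanged, and those for $d[a]$ and $d[i^*]$ are exchanged up to a global sign. Hence the dual of $F_\bullet$ is isomorphic to $F_\bullet(6)[-4]$.
\end{proof}

\section{Failure of the noetherian property}

In this section we exhibit an infinite direct sum inside a cyclic module. We then treat the Koszul and the connected examples, and prove the main theorems. From now on $R=e_0\Pi e_0=C^0$ is graded by $R_b=C_{b,b}$. Since paths in $Q$ alternate between the two vertices, $R$ is generated by the six elements $ux_j,vx_j$.

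\subsection{Paths which leave the spiral}

\begin{proposition}\label{nonnoeth}
For every $r\ge1$, the Veronese algebra $R^{(r)}=\bigoplus_bR_{rb}$ is neither left nor right noetherian.
\end{proposition}

\begin{proof}
Let $\fp=(\alpha_2)$, use the labelling with $c=0$ and $\eta=1$, and let $\gamma_m$ be the increasing path from $0$ to $m$. Consider the cyclic $\N^3$-graded right $R$-module
$$M=R/\alpha_2C^{-1}.$$
Its component $M_m$ is the fibre at $\fp$ of the line bundle $\cL_m(|m|)$. By Proposition \ref{flat}, the class $\xi_m$ of $v^{|m|}\gamma_m$ is a basis of $M_m$. For $t\in\N$ put
$$N_t=\operatorname{span}\{\xi_m:\ m_1=t,\ m_2>t,\ m_3\ge t\}.$$
We claim that $N_t$ is a submodule. By the multigrading it is stable under $ux_j$ and $vx_j$ for $j=2,3$. We show that it is killed by $ux_1$ and $vx_1$.

Let $\xi_m\in N_t$. The labels of $\gamma_m$ include $1,\dots,3t$ and $3t+2$, but not $3t+1$. Hence
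$$\gamma_m=(x_1x_2x_3)^t\,x_2\,\gamma',$$
where all labels of $\gamma'$ exceed $3t+2$. The last step of $\gamma_mx_1$ has label $3t+1$. By Lemma \ref{labels} we may move it to the left through $\gamma'$, which shows that $\gamma_mx_1$ is an $S_\fp$-multiple of $(x_1x_2x_3)^tx_2x_1\gamma'$. The relation \eqref{square} at the corner $t\one$ reads
$$q_2\beta_1\cdot(x_1x_2x_3)^tx_2x_1\gamma'=\alpha_2\cdot(x_1x_2x_3)^tx_1x_2\gamma',$$
and $\beta_1$ is a unit at $\fp$. So $\gamma_mx_1$ vanishes at $\fp$. For $h\in\{u,v\}$ the element $\xi_m\cdot hx_1$ is the class of $v^{|m|}\sigma^m(h)\gamma_mx_1$, and is therefore zero. This proves the claim.

The sum of the $N_t$ is direct, and $N_t$ is nonzero in every degree $b\geq3t+1$. Hence the cyclic $R^{(r)}$-module $\bigoplus_bM_{rb}$ contains an infinite direct sum of nonzero submodules, and $R^{(r)}$ is not right noetherian.

Finally, reversing paths while exchanging the two vertices and exchanging $u$ with $v$ defines an anti-automorphism of $kQ$. It fixes every $r_i$ and every $s_i$. So it induces a graded anti-isomorphism from $e_0\Pi e_0$ to $e_1\Pi e_1$. Both algebras are isomorphic to $C^0$, so $R\cong R^{op}$ as graded algebras, and the statement on the left follows.
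\end{proof}

\subsection{A Koszul algebra}

Let $\tau=(3,3)$. For a finite set $W\subset\Z\times\{0,1,2\}$ consider the matrix algebra
$$\Gamma_W=\bigoplus_{o,o'\in W}\ \bigoplus_{n\ge0}C_{o'+n\tau-o},$$
with rows and columns indexed by $W$ and with the product of $C$. We call the grading by $n$ the \emph{period grading}. Put
\begin{align*}
\Gamma&=\Gamma_{W_0},& W_0&=\{(b,b),(b+1,b):b=0,1,2\},\\
A&=\Gamma_{W_1},& W_1&=\{1,2\}\times\{0,1,2\}.
\end{align*}

\begin{lemma}\label{cover}
For the period grading, $\Gamma$ is Calabi-Yau of dimension $4$ and index $1$.
\end{lemma}

\begin{proof}
Grade $\Pi$ and $F_\bullet$ by the degree in $x_1,x_2,x_3$, so that the degrees of $[g]$ and $[g^*]$ add up to $3$. By Proposition \ref{structure}, $\Gamma$ is the threefold cover of $\Pi$ defined by this grading modulo $3$. That is, it is the image of $\Pi$ under the exact functor
$$Y\longmapsto\bigoplus_{0\le b,b'\le2}\ \bigoplus_{n\in\Z}Y_{b'-b+3n}$$
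on graded bimodules. This functor takes $F_\bullet$ to a projective bimodule resolution of $\Gamma$, in which a generator $[g]$ of degree $l$ from $i$ to $j$ has three lifts, from $(i,b)$ to $(j,b+l)$ for $b\in\Z/3$. The dual of such a lift goes from $(j,b+l)$ to $(i,b)$, and so does one of the lifts of $[g^*]$. Hence the resolution is self-dual as in Proposition \ref{CY}, with a shift by one period.
\end{proof}

\begin{lemma}\label{tilting}
For the period grading, $A$ is Calabi-Yau of dimension $4$ and index $1$.
\end{lemma}

\begin{proof}
For $o\in W_0$ put $P_{o+n\tau}=e_o\Gamma(-n)$. For $o,o'\in W_0+\Z\tau$, the graded maps $P_{o'}\to P_o$ are the left multiplications by elements of $C_{o'-o}$. Let $X_o=P_o$ for the four points $o\in W_0\cap W_1$. For the other two points of $W_1$ define
$$X_{(2,0)}=\Big(P_{(1,0)}^{\oplus2}\xrightarrow{(u,v)}P_{(0,0)}\Big),\qquad
X_{(1,2)}=\Big(P_{(3,2)}\xrightarrow{(v,-u)^{\mathsf T}}P_{(2,2)}^{\oplus2}\Big),$$
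in cohomological degrees $0,1$ and $-1,0$ respectively. The complex $X=\bigoplus_{o\in W_1}X_o$ generates the perfect complexes, since $P_{(0,0)}$ and $P_{(3,2)}$ are recovered from it by taking cones. Put $X_{o+n\tau}=X_o(-n)$.

Let $o=(a,b)\in W_1$ and $o'=(a',b')\in W_1+\Z\tau$. We compute the complex $\Hom^\bullet(X_{o'},X_o)$ of graded maps. It is zero if $b'<b$. Suppose $b'\ge b$, and let $\mathcal E=\bigoplus_{|m|=b'-b}\cL_m$. Then our complex is obtained by applying $H^0$ to a complex of sheaves whose terms are sums of sheaves $\mathcal E(l)$, with $l\ge b'-b-1\ge-1$. These have $H^1=0$ by \eqref{degrees}, so $\Hom^\bullet(X_{o'},X_o)$ computes the hypercohomology of that complex of sheaves.

The differentials are left and right multiplications by $u$ and $v$, and on $\cL_m$ the right multiplications are the left multiplications by $q^mu$ and $v$. The exact sequence
$$0\to\cO(-2)\to\cO(-1)^{\oplus2}\to\cO\to0,$$
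used in each of the two variables of $\Hom$, therefore shows that the complex of sheaves is quasi-isomorphic to $\mathcal E(a'-a)$. Since $b'\ge b$ implies $a'-a\ge-1$, we conclude that $\Hom^\bullet(X_{o'},X_o)$ has cohomology only in degree $0$, equal to $C_{o'-o}$.

These identifications respect composition. Indeed, replacing every $P_o$ by the right $D$-module $D$ turns each $X_o$ into a complex with cohomology $D$ in degree $0$. The resulting multiplicative maps $H^0\Hom^\bullet(X_{o'},X_o)\to D$ are the restrictions of sections to the generic point, that is, the inclusions $C_{o'-o}\subset D$. Thus $\RHom_\Gamma(X,X)$ has cohomology algebra $A$. Now apply Theorem \ref{derivedinv} and Lemma \ref{cover}.
\end{proof}

\begin{proposition}\label{Koszul}
The algebra $A$ has a grading for which it is a Koszul graded quiver algebra with six vertices, Calabi-Yau of dimension $4$.
\end{proposition}

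\begin{proof}
For $o=(a,b)$ and $o'=(a',b')$ in $W_1$, give the summand $C_{o'+n\tau-o}$ of $A$ the degree
$$4n+(a'+b')-(a+b).$$
As $1\le a+b\le4$ on $W_1$, this is positive for $n\ge1$. For $n=0$ and $b'\geq b$ it is positive unless $o'-o$ is $(0,0)$, $(-1,0)$ or $(-1,1)$. By \eqref{degrees}, $C_{0,0}=k$ and $C_{-1,0}=C_{-1,1}=0$. So $A$ is a graded quiver algebra with $A_0=k^6$.

The same formula regrades any bimodule which is graded by periods. This regrading commutes with $\Hom_{A^e}(-,A^e)$ and turns the shift $(1)$ into $(4)$. By Lemma \ref{tilting}, $A$ is now Calabi-Yau of dimension $4$ and index $4$. It is Koszul by Lemma \ref{indexKoszul}.
\end{proof}

\subsection{The connected algebra}

\begin{proposition}\label{Gorenstein}
The algebra $R$ is AS-Gorenstein of dimension $4$.
\end{proposition}

\begin{proof}
We omit grading shifts. Let $e=e_0$, $L=e_1\Pi e$ and $L'=e\Pi e_1$. Multiplying \eqref{res1} on the right by $e$ gives an exact sequence of right $R$-modules
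\begin{equation}\label{periodic}
0\to L\to R^{\oplus2}\to R^{\oplus3}\to R^{\oplus3}\to L\to0 .
\end{equation}
By the self-duality of $F_\bullet$, the functor $\Hom_\Pi(-,\Pi)$ turns the minimal resolution of $k_i$ into a resolution of the simple left module at the same vertex $i$. For $i=1$, multiplying on the left by $e$ gives an exact sequence
\begin{equation}\label{coperiodic}
0\to L'\to R^{\oplus3}\to R^{\oplus3}\to R^{\oplus2}\to L'\to0,
\end{equation}
whose maps are given by the matrices of \eqref{periodic}, acting on the other side.

Splicing copies of \eqref{periodic} gives a free resolution of $L$. Its $R$-dual is obtained by splicing copies of \eqref{coperiodic}. Hence $\Ext^j_R(L,R)=0$ for $j>0$, and the natural map $L'\to\Hom_R(L,R)$ is bijective. It follows that $\Ext^j_R(Pe,R)=0$ for all projective $\Pi$-modules $P$ and all $j>0$, and that $\Hom_R(Pe,R)=e\Hom_\Pi(P,\Pi)$ if $P$ is finitely generated.

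We may therefore compute $\Ext_R^\bullet(k,R)$ from \eqref{res0} multiplied by $e$. The result is $e\Ext^\bullet_\Pi(k_0,\Pi)$, which is $k$ in cohomological degree $4$. Moreover, any $R$-module $N$ is isomorphic to $(N\otimes_Re\Pi)e$, and $\Pi$ has global dimension $4$. So $N$ has a resolution of length at most $4$ by modules $Pe$ with $P$ projective, and $\Ext^j_R(N,R)=0$ for $j>4$. The statements on the left follow from $R\cong R^{op}$.
\end{proof}

\subsection{Proofs of the main theorems}

We use the elementary fact that if a ring $\Lambda$ is right or left noetherian, then so is $e\Lambda e$ for every idempotent $e$.

\begin{proof}[Proof of Theorem \ref{main}]
The Calabi-Yau property is Proposition \ref{CY}, and \eqref{Hilbert} shows that the Gelfand-Kirillov dimension is $6$. By Proposition \ref{structure}, the four spaces $e_i\Pi e_j$ are nonzero subspaces of the domain $C$. Every nonzero ideal meets one of them, so the product of two nonzero ideals is nonzero, and $\Pi$ is prime. By Proposition \ref{nonnoeth} the corner $e_0\Pi e_0=R$ is not noetherian on either side. Hence neither is $\Pi$.
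\end{proof}

\begin{proof}[Proof of Theorem \ref{mainKoszul}]
For $d=4$ take the algebra $A$ of Proposition \ref{Koszul}. It is prime for the same reason as $\Pi$. If $a-b$ is bounded, then \eqref{degrees} and \eqref{Hilbert} give $\dim C_{a,b}=\dim R_b+O(b^2)=O(b^5)$. So $A$ has finite Gelfand-Kirillov dimension. Each corner $e_oAe_o$ is $R^{(3)}$, so $A$ is not noetherian on either side, by Proposition \ref{nonnoeth}. For $d>4$ take the polynomial ring over $A$ in $d-4$ central variables of degree one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainGor}]
The algebra $R$ is a subalgebra of the domain $C$, generated by the $ux_j$ and $vx_j$. Its Hilbert series is the upper left entry of \eqref{Hilbert}, with $t^2$ replaced by $t$. The remaining claims are Propositions \ref{Gorenstein} and \ref{nonnoeth}.
\end{proof}

\begin{remark}\label{Zalgebra}
Let $o_i=(\lceil i/2\rceil,\lfloor i/2\rfloor)$ and $Z_{ij}=C_{o_j-o_i}$ for $i,j\in\Z$. Then $Z=\bigoplus Z_{ij}$ is a $\Z$-algebra of period two, with $Z_{ii}=k$ and $Z_{ij}=0$ for $j<i$. Since $Q$ is bipartite, the category of graded $\Pi$-modules is the product of two copies of the category of $Z$-modules. By Theorem \ref{main}, $Z$ is therefore a connected AS-regular $\Z$-algebra of polynomial growth in the sense of \cite{VdBQ}. The submodules $N_t$ in Proposition \ref{nonnoeth} are graded, so they yield an infinite ascending chain of graded submodules of $P_0$. Hence $Z$ is not noetherian.
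\end{remark}

\end{document}
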